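\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title[CscK metrics on algebraic surfaces]{Constant scalar curvature K\"ahler metrics on algebraic surfaces\\---a numerical criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
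In this paper, we bound a priori the degenerations needed to destabilize a K\"ahler class on a non-ruled projective surface. As a consequence, the class contains a cscK metric if and only if an explicit integral of intersection numbers is positive on a finite dimensional set of piecewise linear paths of divisors. This is a non-uniform Yau-Tian-Donaldson correspondence with real weights. We also determine the minimal non-ruled projective surfaces which have a cscK metric in every K\"ahler class, and we prove the conjecture of LeBrun and Singer relating scalar-flat K\"ahler surfaces to parabolic stability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chen and Cheng \cite{cc2}, \cite{cc3} proved that a K\"ahler class contains a constant scalar curvature K\"ahler (cscK) metric if and only if it is geodesic stable. In \cite{cc3} they asked whether geodesic stability is equivalent to uniform $K$-stability, and to the non-uniform condition of stability for filtrations. They also raised the problem of finding algebraic conditions which can actually be checked.

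The uniform part is now settled. Following Li \cite{Li}, Boucksom-Jonsson \cite{BJ} and Darvas-Zhang \cite{DZ}, Trusiani \cite{Tr1}, \cite{Tr2} showed that uniform $K$-stability implies existence. When there is no cscK metric, these results give an infinite sequence of test configurations, or a non-Archimedean metric of finite energy. They do not give one obstruction described by finitely many data, which is what the Yau-Tian-Donaldson conjecture \cite{Don02} predicted. Liu \cite{Liu} has announced a five dimensional counterexample to that conjecture, and Tian-Zhang \cite{TZ} observed that his example is detected once irrational parameters are allowed.

In dimension two, finite obstructions were known in special situations, notably for the anticanonical class \cite{Tian} and for toric surfaces \cite{Don09}. The main goal of this paper is to obtain them for every K\"ahler class on every non-ruled projective surface.

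Throughout, $X$ is a smooth complex projective surface, $K$ is its canonical class, $H$ is a fixed very ample divisor, and $L\in H^{1,1}(X,\R)$ is a K\"ahler class, not necessarily algebraic. We put
\[
s=\frac{2K\cdot L}{L^2},
\]
so that $-s$ is the average scalar curvature, suitably normalized. We always assume $s\geq0$. This is automatic if $X$ is non-ruled, that is, if its Kodaira dimension is nonnegative. Pullbacks of classes are omitted from the notation.

\begin{defn}
A model is a birational morphism $\pi:Y\to X$ from a smooth projective surface, together with a simple normal crossing divisor $\Theta\subset Y$ containing all exceptional curves. An effective $\R$-divisor $Z$ supported on $\Theta$ is admissible if $P=L-Z$ is nef. A path is a family
\[
Z_t=\sum_{G\subset\Theta}z_G(t)\,G,\qquad t\in[0,\infty),
\]
of admissible divisors on one model, where each $z_G$ is convex, piecewise linear with finitely many breakpoints, and zero for large $t$.
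\end{defn}

Writing $D=Z_{\rm red}$ for the support of $Z$, we define
\begin{equation}\label{Phi}
\Phi(Z)=2(K_Y+D)\cdot P-sP^2,\qquad \cM(Z_\bullet)=\int_0^\infty\Phi(Z_t)\,dt.
\end{equation}
Note that $\Phi(0)=0$. If the slopes and breakpoints are rational and $L-Z_t$ is K\"ahler whenever $Z_t\neq0$, then the path comes from a test configuration whose non-Archimedean $K$-energy is $\cM/L^2$. Thus paths play the role of test configurations with real weights. For instance, if $C\subset X$ is a smooth curve of genus $g$ and $Z_t=(c-t)_+C$, then
\[
\cM=2c\,L\cdot C-c^2(2g-2-sL\cdot C)-\tfrac13sc^3C^2,
\]
which is the slope invariant of Ross and Thomas \cite{RT}.

For a reduced curve $\Gamma\subset X$, let $(Y_\Gamma,\Theta_\Gamma)$ be its minimal log resolution, where $\Theta_\Gamma$ is the reduced total transform. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be a non-ruled projective surface and $L$ a K\"ahler class. The following statements are equivalent.
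\begin{enumerate}
\item The class $L$ contains a cscK metric.
\item $\cM>0$ for every nonzero path.
\item $\cM>0$ for every nonzero path on $(Y_\Gamma,\Theta_\Gamma)$ with at most $r5^r$ breakpoints, where $r$ is the number of components of $\Theta_\Gamma$ and $\Gamma$ runs over the reduced curves with
\begin{equation}\label{degree}
L\cdot\Gamma\leq 2(1+sH\cdot L)\,(K+4H)\cdot L.
\end{equation}
\end{enumerate}
\end{thm}

No uniformity is required in (2) or (3). We will see that finitely many curves $\Gamma$ suffice, even when $L$ varies in a compact set. Hence the existence problem becomes a question about finitely many polynomial inequalities in finitely many real variables.

\begin{cor}\label{semialg}
Let $X$ be a non-ruled projective surface. In any compact semialgebraic subset of the K\"ahler cone, the classes containing a cscK metric form a semialgebraic set.
\end{cor}

\begin{rem}
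The real test configurations of \cite{TZ} have a real polarization on an algebraic total space. In a path the slopes may be irrational too. We do not assert that a destabilizing path can be chosen with rational slopes or breakpoints.
\end{rem}

The functional (\ref{Phi}) is simple enough to be estimated by hand, and we give three applications. Suppose first that $K$ is nef. If $K$ and $sL-K$ are K\"ahler, then a cscK metric exists by Song-Weinkove \cite{SW} and \cite{cc2}. On the other hand, Ross \cite{Ross} and Panov-Ross \cite{PR} showed that exceptional divisors of arithmetic genus at least two make some polarizations unstable. The next theorem locates the dividing line. Note that $sL-K$ is pseudoeffective, since $(sL-K)^2=K^2\geq0$ and $(sL-K)\cdot L=K\cdot L\geq0$.

\begin{thm}\label{minimal}
Let $X$ be a projective surface with $K$ nef.
\begin{enumerate}
\item Let $N_L$ be the negative part of the Zariski decomposition of $sL-K$. If $(X,N_L)$ is log canonical, then $L$ contains a cscK metric.
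\item Every K\"ahler class of $X$ contains a cscK metric if and only if every negative definite configuration of curves on $X$ contracts to log canonical singularities.
\end{enumerate}
\end{thm}

The other two applications concern scalar-flat metrics on ruled surfaces. Let $B$ be a curve of genus $g\geq2$, and let $X$ be the blowup of a $\PP^1$-bundle over $B$ at points $q_1,\dots,q_m$ in distinct fibers. Let $E_i$ be the exceptional curves and $F$ the fiber class. A K\"ahler class $L$ determines weights $\alpha_i=L\cdot E_i/L\cdot F\in(0,1)$. The parabolic slope of a section $S$ of the $\PP^1$-bundle is
\[
\mu(S)=S^2+\sum_{q_i\notin S}\alpha_i-\sum_{q_i\in S}\alpha_i.
\]
One calls $(X,L)$ {\it parabolically stable} if $\mu(S)>0$ for all sections. It is {\it parabolically polystable} if it is stable, or if there are two disjoint sections of slope zero whose union contains every $q_i$. The following statement was conjectured by LeBrun and Singer \cite{LS}.

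\begin{thm}\label{parabolic}
Let $X$ be as above and $K\cdot L=0$. Then $L$ contains a scalar-flat K\"ahler metric if and only if $(X,L)$ is parabolically polystable.
\end{thm}

The case $m=0$ is due to Burns-de Bartolomeis \cite{BdB}, and the case where $X$ has holomorphic vector fields is due to LeBrun \cite{LeB} and LeBrun-Singer \cite{LS}. Starting from a stable parabolic structure, Rollin-Singer \cite{RS} constructed scalar-flat metrics on certain iterated blowups, in classes near the boundary of the K\"ahler cone. They obtained in this way scalar-flat metrics on a ten point blowup of $\PP^2$. For very general points, we show that the obvious necessary condition on the class is sufficient.

\begin{thm}\label{plane}
Let $X$ be the blowup of $\PP^2$ at $k\geq10$ very general points. Then every K\"ahler class $L$ with $K\cdot L=0$ contains a scalar-flat K\"ahler metric.
\end{thm}

All the metrics in this paper are produced by Trusiani's theorem, and so ultimately by the estimates of Chen and Cheng. Our contribution is on the side of stability. The passage from test configurations to paths uses the flag ideals of Mumford \cite{Mum}, Ross-Thomas \cite{RT} and Odaka \cite{Od1}, and paths are a divisorial version of the test curves of Ross-Witt Nystr\"om \cite{RWN}. Reductions to divisors on surfaces were obtained in \cite{PR} for slope stability, and by Hattori \cite{Hat} for $J$-stability.

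The proof of Theorem \ref{main} has two main steps. First, one may discard any initial segment of a path, so a destabilizing path can be made to start where $\Phi$ is almost nonpositive. This single inequality bounds $(K_Y+D)\cdot P$, and hence the degree of every curve of $X$ which occurs in the path. Second, on a fixed model we minimize a quadratic functional under convexity constraints. Because distinct curves intersect nonnegatively, there is a minimizer with a bounded number of linear pieces. The first step uses that $K$ is pseudoeffective, and we leave the following open.

\begin{q}
Is non-existence of a cscK metric on an arbitrary ruled surface always detected by finitely many valuations with real weights?
\end{q}

The rest of the paper is arranged as follows.

In section 2, we express stability in terms of paths.

In section 3, we bound the curves in a destabilizing path.

In section 4, we bound the number of breakpoints, and prove Theorem \ref{main} and Corollary \ref{semialg}.

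In section 5, we prove Theorem \ref{minimal}.

In section 6, we prove Theorems \ref{parabolic} and \ref{plane}.

In the appendix, we carry out the intersection theory needed in section 2.

\section{The $K$-energy of a path of divisors}

\subsection{Elementary inequalities}
The {\it positive cone} of a surface is the component of $\{\xi\in H^{1,1}(\R):\xi^2>0\}$ containing the K\"ahler classes. By the Hodge index theorem, $\xi\cdot\xi'\geq(\xi^2\,\xi'^2)^{1/2}$ on its closure. A class is nef if and only if it lies in this closure and is nonnegative on all curves \cite{DP}. Two consequences will be used without comment.
\begin{itemize}
\item If $P$ is nef, $E$ is an effective divisor, and $P+E$ is nonnegative on the components of $E$, then $P+E$ is nef and $(P+E)^2\geq P^2$.
\item The push-forward of a nef class $P$ under a birational morphism of smooth surfaces is nef, with square at least $P^2$.
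\end{itemize}
We write $\xi^a$ for the orthogonal projection of $\xi$ to the real N\'eron-Severi space. It has the same degree as $\xi$ on every curve. If $\xi$ is in the positive cone then $\xi^a$ is big, and if $\xi$ is K\"ahler then $\xi^a$ is ample.

Log discrepancies are denoted by $A_{(X,\Delta)}(G)$, and $A(G)=A_{(X,0)}(G)$. Recall that $(X,\Delta)$ is log canonical (lc) if $\Delta\geq0$ has multiplicity at most $1$ at each point, and that these multiplicities are at most $H\cdot\Delta$. For an admissible $Z$, the letters $P$ and $D$ always have the meaning in (\ref{Phi}). Since $sL^2=2K\cdot L$, we have
\begin{equation}\label{Kterm}
2K\cdot P-sP^2=-2K\cdot Z+s(L^2-P^2)\geq-2K\cdot Z,\qquad |K\cdot Z|\leq C_0\,L\cdot Z.
\end{equation}
Here $C_0$ is chosen so that $C_0L\pm K$ are K\"ahler.

\begin{lem}\label{lc}
Let $Z$ be admissible on $Y$, let $\nu:Y\to Y'$ be a morphism over $X$ to a smooth surface birational to $X$, and let $\Delta$ be supported on $\nu_*D$. Then
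\[
(K_Y+D)\cdot P=(K_{Y'}+\Delta)\cdot\nu_*P+\sum_{G\subset D}A_{(Y',\Delta)}(G)\,P\cdot G.
\]
In particular, $(K_Y+D)\cdot P\geq(K_{Y'}+\Delta)\cdot\nu_*P$ if $(Y',\Delta)$ is lc.
\end{lem}
\begin{proof}
The coefficient of $G\subset D$ in $K_Y+D-\nu^*(K_{Y'}+\Delta)$ is $A_{(Y',\Delta)}(G)$. Any other component $G$ of this divisor is exceptional over $X$ and not contained in $Z$. Then $0\leq P\cdot G=-Z\cdot G\leq0$.
\end{proof}

\begin{lem}\label{convex}
Let $x:[0,\infty)\to[0,1]$ be convex, piecewise linear and eventually zero. If $h$ is a bounded measurable function with $\int_0^yh\geq0$ for all $y\in[0,1]$, then $\int_{\{x>0\}}h(x(t))\,dt\geq0$.
\end{lem}
\begin{proof}
The integral equals $\int_0^{x(0)}h(y)w(y)\,dy$, where $w=1/|x'|$. By convexity $w$ is a non-increasing step function of $y$. Hence it is a positive combination of indicator functions of intervals $[0,y_j]$.
\end{proof}

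\begin{lem}\label{basic}
Put $\alpha=1/(H\cdot L)$. Every admissible divisor $Z=\sum z_GG$ satisfies
\begin{gather}
\alpha z_G\leq A(G),\qquad (K_Y+D)\cdot P\geq K\cdot P+\alpha\,Z\cdot P,\label{alpha}\\
Z\cdot P\geq\frac{(L\cdot Z)(L\cdot P)}{L^2},\label{hodge}
\end{gather}
and every path satisfies
\begin{equation}\label{norms}
\int_0^\infty L\cdot Z_t\,dt\leq3\int_0^\infty Z_t\cdot P_t\,dt.
\end{equation}
\end{lem}
\begin{proof}
For $\delta>0$ the class $P^a+\delta H$ is big, hence represented by an effective $\R$-divisor $E$. The divisor $Z+E$ has degree zero on the exceptional curves, so it is the pullback of $\Delta=\pi_*(Z+E)$. Therefore $z_G\leq\ord_G\Delta\leq A(G)\,H\cdot(L+\delta H)$. Let $\delta\to0$ and apply Lemma \ref{lc} to get (\ref{alpha}).

Next, (\ref{hodge}) follows from $Z\cdot P=L\cdot P-P^2$ and $P^2\leq(L\cdot P)^2/L^2$. Finally, (\ref{norms}) follows from (\ref{hodge}) and Lemma \ref{convex}, with $x=L\cdot Z_t/L^2$ and $h(y)=3y(1-y)-y$.
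\end{proof}

\subsection{Comparison with test configurations}
By a test configuration we mean the following data. First, a smooth projective threefold $\cX$ with a $\mathbb{C}^*$-equivariant birational morphism to $X\times\PP^1$, which is an isomorphism over $\PP^1\setminus\{0\}$. Second, a relatively nef class $\cL=L-\cD$, where $\cD$ is an $\R$-divisor supported on the central fiber $\cX_0$. After adding a multiple of $\cX_0$, we assume that $\cD$ does not contain the strict transform of $X\times\{0\}$.

For a component $E$ of $\cX_0$, let $a_E$ be the log discrepancy of the restriction of $\ord_E$ to $\mathbb{C}(X)$. Up to the factor $L^2$, the non-Archimedean entropy, $J$-functional and $K$-energy of \cite{BHJ} are
\[
\Ent=\sum_Ea_E\,\cL^2\cdot E,\qquad J=-\tfrac13\cL^3\geq0,\qquad M=\Ent+K\cdot\cL^2+sJ.
\]
With the same normalization, the Donaldson-Futaki invariant is at least $M$. We need the following known results.

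\begin{thm}\label{known}
\begin{enumerate}
\item (\cite{Tr2}, Theorem A; see \cite{Tr1} for rational $L$.) Suppose there is $\eps>0$ with $M\geq\eps J$ for all relatively K\"ahler test configurations. Then $L$ contains a cscK metric.
\item (\cite{BDL}, \cite{DR}, \cite{SD}.) If $L$ contains a cscK metric, then $M\geq0$. If moreover no nonzero holomorphic vector field on $X$ has a zero, then $M\geq\eps J$ for some $\eps>0$.
\item (\cite{BHJ}, section 9.) One has $\Ent\geq\alpha J$.
\end{enumerate}
\end{thm}

The inequalities in (2) pass to relatively nef classes by continuity. In (3), $\alpha$ is a lower bound for the alpha invariant. The statement extends from rational to real algebraic classes by continuity, and neither side changes when $L$ is replaced by $L^a$.

The proof of the next proposition is postponed to the appendix.

\begin{prop}\label{slice}
\begin{enumerate}
\item For each relatively K\"ahler test configuration with $\cD$ rational, there is a path with
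\[
M\geq\cM(Z_\bullet),\qquad K\cdot\cL^2=-2\int_0^\infty K\cdot Z_t\,dt.
\]
\item For each path, there is a sequence of test configurations along which $M\to\cM(Z_\bullet)$ and $J\to\int_0^\infty(L^2-P_t^2)\,dt$.
\end{enumerate}
\end{prop}

\begin{thm}\label{paths}
\begin{enumerate}
\item If there is $\eps>0$ with $\cM\geq\eps\int_0^\infty L\cdot Z_t\,dt$ for all paths, then $L$ contains a cscK metric.
\item If $L$ contains a cscK metric, then $\cM\geq0$ for all paths. If moreover no nonzero holomorphic vector field on $X$ has a zero, then $\cM>0$ for all nonzero paths.
\end{enumerate}
\end{thm}
\begin{proof}
For a test configuration as in Proposition \ref{slice}(1), the assumption of (1) and (\ref{Kterm}) give $|K\cdot\cL^2|\leq2C_0M/\eps$. Hence
\[
\alpha J\leq\Ent\leq M+|K\cdot\cL^2|\leq(1+2C_0/\eps)M.
\]
This extends to real $\cD$ by continuity, and Theorem \ref{known}(1) applies.

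Point (2) follows from Theorem \ref{known}(2) and Proposition \ref{slice}(2), once we know that $L^2-P^2=L\cdot Z+Z\cdot P$ is positive for $Z\neq0$. This is clear if $L\cdot Z>0$. Otherwise $Z$ is exceptional and $Z\cdot P=-Z^2>0$.
\end{proof}

In particular, a pointwise inequality is enough for existence.

\begin{cor}\label{pointwise}
If $\Phi(Z)\geq0$ for all admissible divisors, then $L$ contains a cscK metric.
\end{cor}
\begin{proof}
Suppose $y=L\cdot Z/L^2>0$, and put $\Delta=\pi_*Z/(H\cdot Z)$. The pair $(X,\Delta)$ is lc. We use Lemma \ref{lc}, (\ref{Kterm}), and the inequality (\ref{hodge}) for $\pi_*Z$ to obtain
\[
\Phi(Z)\geq-2K\cdot Z+\frac{2(L\cdot Z)(L\cdot P)}{L^2\,(H\cdot Z)}\geq c_1(1-y)-C_1y.
\]
Here $c_1,C_1>0$ depend only on $X$, $L$ and $H$. So there is $\eta\in(0,1)$ such that $\Phi\geq\eta$ whenever $0<y\leq\eta$. Lemma \ref{convex} with $h(y)=\eta\chi_{(0,\eta]}(y)-\eta^2y$ now gives $\cM\geq\eta^2\int y\,dt$ for every path, and Theorem \ref{paths}(1) applies.
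\end{proof}

\section{A priori bound for the destabilizing curves}

In this section and the next, $X$ is non-ruled, so $K$ is pseudoeffective. Unless stated otherwise we also assume $K\not\equiv0$, so that $s>0$. For $0<\eps\leq\min(\alpha/2,s/4)$ define
\begin{equation}\label{Phieps}
\Phi_\eps(Z)=\Phi(Z)-2\eps Z\cdot P=2(K_Y+D-\eps L)\cdot P-(s-2\eps)P^2,
\end{equation}
and let $\cM_\eps$ be its integral along a path.

\subsection{Degree estimate}
The following estimate is uniform over all models. The use of an adjoint class in its second half is familiar from the theory of log birational boundedness, see \cite{HMX}.

\begin{thm}\label{estimate}
Let $Z$ be admissible with $\Phi_\eps(Z)<0$, and put $\lambda=(1+sH\cdot L)^{-1}$. Then $P^2\geq\lambda^2L^2$, and the curve $\Gamma=\pi_*D$ satisfies (\ref{degree}).
\end{thm}
\begin{proof}
Since $K\cdot P\geq0$, (\ref{alpha}) gives
\[
0>\Phi_\eps(Z)\geq\alpha Z\cdot P-sP^2=\alpha L\cdot P-(\alpha+s)P^2.
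\]
Thus $P^2>\lambda L\cdot P$. Together with $P^2\leq(L\cdot P)^2/L^2$, this gives $L\cdot P>\lambda L^2$, and so $P^2>\lambda^2L^2$. Moreover, $P-\frac\lambda2L$ has positive square and positive product with $P$. Hence it lies in the positive cone, and
\begin{equation}\label{RL}
R\cdot L\leq\frac2\lambda R\cdot P\qquad\text{for every nef class $R$ on $Y$.}
\end{equation}
On the other hand, $\Phi_\eps(Z)<0$ also implies
\begin{equation}\label{KDP}
(K_Y+D)\cdot P<\frac s2P^2+\eps Z\cdot P\leq\frac s2L\cdot P\leq K\cdot L.
\end{equation}

Run the $(K_Y+D)$-minimal model program over $X$. It ends with $\nu:Y\to Y_1$ and a dlt pair $(Y_1,D_1)$ such that $K_{Y_1}+D_1$ is nef over $X$ and
\[
K_Y+D=\nu^*(K_{Y_1}+D_1)+E,\qquad E\geq0\text{ exceptional.}
\]
By the cone theorem (\cite{KM}, Theorems 3.7 and 3.35), every $(K_{Y_1}+D_1)$-negative extremal ray is spanned by a curve $C$ with $(K_{Y_1}+D_1)\cdot C\geq-4$. Such a curve is not contracted in $X$, so $H\cdot C\geq1$. Therefore $R=\nu^*(K_{Y_1}+D_1)+4H$ is nef. We have $R\cdot L=(K+\Gamma+4H)\cdot L\geq\Gamma\cdot L$, while $R\cdot P\leq(K+4H)\cdot L$ by (\ref{KDP}). Now (\ref{RL}) gives (\ref{degree}).
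\end{proof}

\begin{prop}\label{reduce}
Suppose some path has $\cM_\eps<0$. Then there are a curve $\Gamma$ satisfying (\ref{degree}) and a path on $(Y_\Gamma,\Theta_\Gamma)$ with $\cM_\eps<0$ and $P_0^2\geq\lambda^2L^2$.
\end{prop}
\begin{proof}
Let $t_0=\inf\{t:\Phi_\eps(Z_t)<0\}$. The integral of $\Phi_\eps$ over $[t_0,\infty)$ is negative. So we can choose $t_1\geq t_0$ such that both $\Phi_\eps(Z_{t_1})$ and the integral over $[t_1,\infty)$ are negative. Replace $Z_t$ by $Z_{t+t_1}$. Theorem \ref{estimate} then applies to $Z_0$, and we take $\Gamma=\pi_*D_0$.

The total transform of $\Gamma$ on $Y$ has simple normal crossings, so $\pi$ factors through a morphism $\nu:Y\to Y_\Gamma$. Since $Z_t\leq Z_0$, the divisors $Z_t'=\nu_*Z_t$ are supported on $\Theta_\Gamma$, and they form a path. Their supports $D_t'$ have simple normal crossings, so Lemma \ref{lc} gives
\[
(K_{Y_\Gamma}+D'_t)\cdot P_t'\leq(K_Y+D_t)\cdot P_t.
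\]
Also $L\cdot P_t'=L\cdot P_t$ and $P_t'^2\geq P_t^2$. By (\ref{Phieps}), $\Phi_\eps(Z_t')\leq\Phi_\eps(Z_t)$.
\end{proof}

\subsection{Finiteness of numerical types}
The curves $\Gamma$ may move in families, and the nef cone of $Y_\Gamma$ may vary. We show that this variation is harmless. Fix a compact set $\mathcal K$ of K\"ahler classes and numbers $d,v>0$, and consider reduced curves with $H\cdot\Gamma\leq d$.

The components of such curves lie in finitely many numerical classes. Hence the arithmetic genus and the total $\delta$-invariant of $\Gamma$ are bounded, and so is the number of blowups in $Y_\Gamma\to X$. It follows that there are finitely many possibilities for the data
\begin{equation}\label{type1}
[\pi_*G]\in NS(X),\qquad G\cdot G',\qquad K_{Y_\Gamma}\cdot G\qquad(G,G'\subset\Theta_\Gamma).
\end{equation}
If $C\subset Y_\Gamma$ is an irreducible curve not in $\Theta_\Gamma$, then
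\begin{equation}\label{outside}
0\leq G\cdot C\leq\Gamma\cdot\pi_*C\leq C_2\,H\cdot C,\qquad C^2\geq-2-K_{Y_\Gamma}\cdot C\geq-C_2\,H\cdot C.
\end{equation}
Here $C_2$ depends only on $X$, $H$ and $d$.

\begin{lem}\label{neftest}
There is a constant $d'$, depending only on $X,H,\mathcal K,d,v$, with the following property. Let $L\in\mathcal K$, let $Z\geq0$ be supported on $\Theta_\Gamma$, and suppose that $P=L-Z$ satisfies $P^2\geq v$ and $L\cdot P>0$. If $P$ is nonnegative on the components of $\Theta_\Gamma$ and on all irreducible curves with $H\cdot C\leq d'$, then $P$ is nef.
\end{lem}
\begin{proof}
Let $\delta=v/(4L^2)$. As $L\cdot P\leq L^2$, the class $P-\delta L$ lies in the positive cone. So $(P-\delta L)^a$ is represented by an effective $\R$-divisor $E$, and $H\cdot E\leq H\cdot L$. The coefficient in $E$ of an irreducible curve $C\not\subset\Theta_\Gamma$ is thus at most $H\cdot L/H\cdot C$. By (\ref{outside}),
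\[
P\cdot C=\delta L\cdot C+E\cdot C\geq\delta L\cdot C-C_2\,H\cdot L.
\]
This is positive once $H\cdot C$ is large, uniformly for $L\in\mathcal K$.
\end{proof}

Define the {\it type} of $\Gamma$ to be the data (\ref{type1}), together with the set of vectors $([\pi_*C],(G\cdot C)_G)$ of the irreducible curves $C\not\subset\Theta_\Gamma$ with $H\cdot C\leq d'$. By (\ref{outside}) there are finitely many types. Since $P_t^2\geq P_0^2$ along a path, we obtain:

\begin{cor}\label{types}
Let $L\in\mathcal K$, and let $\Gamma$, $\Gamma'$ have the same type. Given a path on $Y_\Gamma$ with $P_0^2\geq v$, the same coefficients define a path on $Y_{\Gamma'}$, with the same values of $\Phi$ and $\Phi_\eps$.
\end{cor}

\section{Piecewise linear minimizers and existence of cscK}

The following is the second estimate needed for Theorem \ref{main}.

\begin{thm}\label{PL}
Let $(Y,\Theta)$ be a model such that $\Theta$ has $r$ components. For any path on it, there is another one with the same $Z_0$, with at most $r5^r$ breakpoints, and with no larger value of $\cM_\eps$.
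\end{thm}
\begin{proof}
The times at which the coefficients reach zero cut $\{t:Z_t\neq0\}$ into at most $r$ intervals. Let $[a,b]$ be one of them, and let $D$ be the support of $Z_t$ for $a\leq t<b$. Put $\sigma=s-2\eps>0$, $\beta=K_Y+D-\eps L$, and
\[
f(Z)=2\beta\cdot(L-Z)-\sigma(L-Z)^2.
\]
Then $f\geq\Phi_\eps$ on admissible divisors supported on $D$, with equality on the given path for $a\leq t<b$.

Consider all families of admissible divisors supported on $D$, parametrized by $[a,b]$, with the given values at $a$ and $b$, whose coefficients are convex and lie above the one-sided tangent lines of the given coefficients at $a$ and $b$. Any such family can be glued to the rest of the path without losing convexity, also after the neighboring intervals have been modified in the same way. The coefficients are non-increasing, so admissibility only means that $P_t$ is nonnegative on curves.

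These families form a compact set in the uniform topology. Among the minimizers of $\int_a^bf(Z_t)dt$, choose one which minimizes $\int_a^b\sum_Gz_G\,dt$, and call it $Z_t$ from now on. It suffices to show that it has at most $5^r$ linear pieces.

Let $I\subset[a,b]$ be a closed interval. Call a partition $\Lambda\sqcup\Sigma\sqcup\cF$ of the components of $D$ {\it adapted} to $I$ if
\begin{itemize}
\item $z_G$ is affine on $I$ for $G\in\Lambda$;
\item $P_t\cdot G$ is constant on $I$ for $G\in\Sigma$, and $\Sigma$ is negative definite.
\end{itemize}
The partition with $\Lambda=\Sigma=\emptyset$ is adapted to $[a,b]$. If $\cF=\emptyset$, then $Z_t$ is affine on $I$. So the theorem follows by applying the next claim at most $r$ times.

\medskip
\noindent{\bf Claim.} {\it If $\cF\neq\emptyset$, then $I$ is a union of at most five intervals, each of which has an adapted partition with a smaller $\cF$.}
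\medskip

For $G\in\cF$, let $G^*=G+\sum_{W\in\Sigma}c_WW$ be the divisor orthogonal to $\Sigma$. Negative definiteness gives $c_W\geq0$. Hence $G^*\cdot C\geq0$ for every irreducible curve $C\neq G$. On $I$ we can write
\begin{equation}\label{decomp}
Z_t=(\text{an affine function of $t$})+\sum_{G\in\cF}z_G(t)\,G^*.
\end{equation}
Put $p_G(t)=P_t\cdot G$. As $G^*\cdot G=G^{*2}$, it follows from (\ref{decomp}) that
\begin{equation}\label{concave}
p_G+G^{*2}z_G\quad\text{is concave on $I$.}
\end{equation}
We will only change $Z_t$ in the directions $G^*$, and only on compact subsets of the interior of $I$. This does not affect $P_t\cdot W$ for $W\in\Sigma$. By (\ref{decomp}), all coefficients remain convex as long as the $z_G$ with $G\in\cF$ do. The derivative of $f$ in the direction $G^*$ is
\begin{equation}\label{gradient}
2\sigma P\cdot G^*-2\beta\cdot G^*=2\sigma(p_G-\gamma_G),
\end{equation}
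where $\gamma_G$ is constant on $I$. If some $G\in\cF$ has $\gamma_G\leq0$, we fix such a $G$. Otherwise we fix any $G\in\cF$. Put $\gamma=\max(\gamma_G,0)$.

\medskip
\noindent{\it Step 1. After removing from $I$ at most two intervals on which $z_G$ is affine, what remains is empty or is an interval $I'$ on which $p_G\geq\gamma$.}

If $\gamma_G\leq0$ we take $I'=I$. So assume $\gamma_{G'}>0$ for all $G'\in\cF$. Let $t_0$ be an interior point with $p_G(t_0)<\gamma_G$, and put
\[
\cF_-=\{G'\in\cF:p_{G'}(t_0)<\gamma_{G'}\}.
\]
On a short interval around $t_0$, replace $z_{G'}$ in (\ref{decomp}) by its chord, for every $G'\in\cF_-$.

We check that the new $P_t$ is nonnegative on each irreducible curve $C$. If $C\in\cF\setminus\cF_-$, then $p_C(t_0)\geq\gamma_C>0$, and this positivity persists when the interval is short. For any other $C$, the new function $P_t\cdot C$ is concave on the short interval by (\ref{decomp}), and its values at the endpoints are unchanged. So it is nonnegative.

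By (\ref{gradient}), this replacement strictly decreases $\int f$ unless it changes nothing. Therefore $z_G$ is affine near $t_0$. Thus $z_G$ is affine on each component of $\{p_G<\gamma_G\}$, and $p_G$ is concave there by (\ref{concave}). Such a component cannot have $p_G=\gamma_G$ at both endpoints. Hence it contains an endpoint of $I$, which proves Step 1.

\medskip
\noindent{\it Step 2. Analysis on $I'$.}

Suppose we lower $z_G$ in (\ref{decomp}) on a compact subset of the interior of $I'$, keeping it convex and keeping $p_G\geq\gamma$. The degree of $P_t$ on any other curve does not decrease, so the new divisors are admissible. By (\ref{gradient}), $f$ does not increase. By our choice of minimizer, no nontrivial change of this kind exists.

Let $t_1<t_2$ be interior points of $I'$. Let $\ell_1$ be the right tangent line of $z_G$ at $t_1$, and $\ell_2$ the left tangent line at $t_2$. We distinguish two cases.

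(1) $G^{*2}\geq0$. Then lowering $z_G$ does not decrease $p_G$, so $z_G=\max(\ell_1,\ell_2)$ on $[t_1,t_2]$. Letting $t_1,t_2$ tend to the endpoints, we see that $I'$ is a union of two intervals on which $G$ can be moved to $\Lambda$.

(2) $G^{*2}=-e<0$. The function $y=z_G-(p_G-\gamma)/e$ is convex by (\ref{concave}), and $y\leq z_G$ on $I'$. Lowering $z_G$ preserves $p_G\geq\gamma$ as long as it stays above $y$. So $z_G=\max(\ell_1,y,\ell_2)$ on $[t_1,t_2]$. In the limit this holds on $I'$, with the tangent lines at its endpoints. The sets $\{z_G=\ell_1\}$ and $\{z_G=\ell_2\}$ are intervals containing the respective endpoints, and there $G$ can be moved to $\Lambda$. Between them $z_G=y$, that is, $p_G=\gamma$. There $G$ can be moved to $\Sigma$, which stays negative definite because $G^{*2}<0$.

This proves the claim.
\end{proof}

To take limits we need to control the tail of a path. Write $|Z|$ for the largest coefficient of $Z$.

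\begin{lem}\label{small}
For each model there is $\eta>0$ such that $\Phi(Z)\geq3Z\cdot P>0$ for all admissible $Z$ with $0<|Z|\leq\eta$.
\end{lem}
\begin{proof}
For small $Z$, (\ref{hodge}) gives $Z\cdot P\geq L\cdot Z/2$. If $L\cdot Z=0$, then $Z\cdot P=-Z^2$. In both cases $Z\cdot P>0$. Since $A(G)\geq1$, Lemma \ref{lc} and (\ref{Kterm}) give
\[
\Phi(Z)\geq2\sum_{G\subset D}P\cdot G-2C_0L\cdot Z\geq\Big(\frac2{|Z|}-4C_0\Big)Z\cdot P.\qedhere
\]
\end{proof}

Now we are ready to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
On a non-ruled surface no nonzero holomorphic vector field has a zero, so $(1)\Rightarrow(2)$ is Theorem \ref{paths}(2). The implication $(2)\Rightarrow(3)$ is trivial. If $K\equiv0$ then (1) holds by Yau's theorem. So assume that $K\not\equiv0$ and that there is no cscK metric. We will find a path violating (3).

Let $\eps_k\searrow0$. By Theorem \ref{paths}(1) and (\ref{norms}), for each $k$ there is a path $Z^k_\bullet$ with $\cM_{\eps_k}<0$. By Proposition \ref{reduce} and Theorem \ref{PL}, we may assume that it lies on $Y_{\Gamma_k}$ with $\Gamma_k$ satisfying (\ref{degree}), that $(P^k_0)^2\geq\lambda^2L^2$, and that its number of breakpoints is bounded as in (3). After passing to a subsequence, all $\Gamma_k$ have the same type. By Corollary \ref{types}, we may then assume that all the paths lie on one model $Y_\Gamma$.

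Let $\eta$ be given by Lemma \ref{small} for this model. Then $\Phi_{\eps_k}(Z)\geq0$ when $|Z|\leq\eta$, so $|Z_0^k|>\eta$. Rescaling $t$ multiplies $\cM_{\eps_k}$ by a positive constant, so we may normalize $|Z_1^k|=\eta$.

The coefficients are convex, and uniformly bounded by (\ref{alpha}). Along a subsequence they converge locally uniformly on $(0,\infty)$, and the breakpoints converge in $[0,\infty]$. Extend the limit $Z_t$ continuously to $t=0$. It consists of admissible divisors, it is convex and piecewise linear with at most $r5^r$ breakpoints, and it satisfies $|Z_1|=\eta$ and $P_0^2\geq\lambda^2L^2$.

For fixed $t>0$ and large $k$, the support of $Z_t^k$ contains that of $Z_t$. Since $P_t^k$ is nef, we obtain
\[
\Phi(Z_t)\leq\liminf_{k\to\infty}\Phi_{\eps_k}(Z^k_t).
\]
The functions $\Phi_{\eps_k}(Z_t^k)$ are uniformly bounded on $(0,1)$ and nonnegative on $[1,\infty)$. By Fatou's lemma,
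\[
\int_0^\infty\Phi(Z_t)\,dt\leq0.
\]
On its last, unbounded, linear piece $Z_t$ is constant. If this constant were nonzero, the integral would be $+\infty$ by Lemma \ref{small}. Hence $Z_\bullet$ is a nonzero path which violates (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{semialg}]
We may assume $K\not\equiv0$. Let $\mathcal K$ be the given compact set. Choose $d$ and $v>0$ such that for all $L\in\mathcal K$ we have $\lambda^2L^2\geq v$, and (\ref{degree}) implies $H\cdot\Gamma\leq d$. Pick one curve $\Gamma$ of each type.

By the preceding proof, a class $L\in\mathcal K$ has no cscK metric if and only if one of these finitely many models carries a nonzero path with at most $r5^r$ breakpoints, $P_0^2\geq v$ and $\cM\leq0$. Such a path is determined by its breakpoints and by its values at these points and at $0$. By Lemma \ref{neftest}, all the conditions are semialgebraic in these variables and $L$. The Tarski-Seidenberg theorem finishes the proof.
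\end{proof}

\section{Minimal surfaces}

In this section $K$ is nef, and we prove Theorem \ref{minimal}. We begin with point (1). By Yau's theorem we may assume $s>0$. By Corollary \ref{pointwise}, it is enough to show the following.

\begin{prop}
If $s>0$ and $(X,N_L)$ is lc, then $\Phi(Z)\geq0$ for all admissible $Z$.
\end{prop}
\begin{proof}
Put $\bar Z=\pi_*Z$ and $\bar P=L-\bar Z$. Consider the effective $\R$-divisors $N$ supported on $\bar Z$ such that $sL-K-N$ is nonnegative on every component of $\bar Z$. The part of $N_L$ supported on $\bar Z$ is one of them. They form a closed set, stable under coefficientwise minimum, so there is a smallest one, $N\leq N_L$. By minimality, $sL-K-N$ has degree zero on the components of $N$.

Put $\beta=K+N$ and $\xi=sL-\beta$. Then $\xi\cdot\bar Z\geq0$, $\xi\cdot N=0$ and $N^2\leq0$. Using $(sL-K)^2=K^2$, we compute
\[
\xi^2=K^2-N^2\geq0,\qquad\beta^2-\xi^2=2sN\cdot L\geq0.
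\]
The pair $(X,N)$ is lc, so Lemma \ref{lc} gives
\[
s\Phi(Z)\geq2s\beta\cdot\bar P-s^2\bar P^2=\beta^2-w^2,\qquad\text{where }w=s\bar P-\beta=\xi-s\bar Z.
\]
If $w^2\leq0$ we are done. If $-w$ is in the positive cone, then $\beta\cdot\bar P\geq s\bar P^2\geq0$ and we are done too. Finally suppose that $w$ is in the positive cone. Then $\xi\cdot L\geq w\cdot L>0$, so $\xi$ is a nonzero class in the closed positive cone. Hence $\xi\cdot w>0$ and
\[
(\xi^2\,w^2)^{1/2}\leq\xi\cdot w\leq\xi^2.
\]
It follows that $w^2\leq\xi^2\leq\beta^2$.
\end{proof}

For a negative definite curve $\Gamma\subset X$, let $\Delta_\Gamma\geq0$ be the divisor supported on $\Gamma$ such that $K+\Delta_\Gamma$ has degree zero on each component. The contraction of $\Gamma$ is lc exactly when $(X,\Delta_\Gamma)$ is. The second half of the next proof follows Odaka's idea of destabilizing by a negative log discrepancy \cite{Od2}, combined with the choice of polarization in \cite{PR}.

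\begin{proof}[Proof of Theorem \ref{minimal}(2)]
Suppose all contractions are lc. Given $L$, let $\Gamma$ be the support of $N_L$. On each component $C$ of $\Gamma$ we have $(\Delta_\Gamma-N_L)\cdot C=-sL\cdot C\leq0$. So $N_L\leq\Delta_\Gamma$, the pair $(X,N_L)$ is lc, and point (1) applies.

Conversely, suppose $\Gamma$ is negative definite and some component $G$ of $\Theta_\Gamma$ has $A_{(X,\Delta_\Gamma)}(G)<0$. Let $W\geq0$ be the divisor supported on $\Theta_\Gamma$ with $W\cdot G=-1$ and with degree zero on the other components. Let $L_0$ be the sum of $H$ and an effective divisor supported on $\Gamma$, chosen so that $L_0$ is orthogonal to the components of $\Gamma$. On curves outside $\Theta_\Gamma$ we have $L_0\cdot C\geq H\cdot C$, while $W\cdot C$ is at most a fixed multiple of $H\cdot C$. So $L_0-xW$ is nef for $0\leq x\leq c$, if $c$ is small.

Thus $Z_t=(c-t)_+W$ is a path for the ample class $L=L_0+\delta H$, for every $\delta>0$. We have $(K_{Y_\Gamma}+W_{\rm red})\cdot W=-A_{(X,\Delta_\Gamma)}(G)$. Hence, as $\delta\to0$,
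\[
\Phi(xW)\longrightarrow2xA_{(X,\Delta_\Gamma)}(G)-\frac{2K\cdot L_0}{L_0^2}\,x^2W^2
\]
uniformly for $0<x\leq c$. Choosing first $c$ and then $\delta$ small, we get $\cM<0$. By Theorem \ref{paths}(2), $L$ contains no cscK metric.
\end{proof}

\section{Scalar-flat K\"ahler surfaces}

In this section $K\cdot L=0$. So cscK metrics are scalar-flat, and by Lemma \ref{lc},
\begin{equation}\label{flat}
\Phi(Z)=2(K_Y+D)\cdot P\geq2K\cdot P=-2K\cdot Z.
\end{equation}

\subsection{Rational surfaces}
\begin{thm}\label{rational}
Let $X$ be a rational surface such that $K\cdot C\leq0$ for every rational curve $C\subset X$, smooth or not. Then every K\"ahler class with $K\cdot L=0$ contains a scalar-flat K\"ahler metric.
\end{thm}
\begin{proof}
Let $Z$ be admissible. If all components of $D$ are rational, then $\Phi(Z)\geq0$ by (\ref{flat}). Otherwise $D$ has a component $G$ of positive genus. Since $Y$ is rational, $h^0(K_Y+G)=h^0(K_G)>0$. So $K_Y+D$ is effective, and again $\Phi(Z)\geq0$. Now apply Corollary \ref{pointwise}.
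\end{proof}

On the blowup of $\PP^2$ at very general points, every rational curve satisfies $K\cdot C<0$ by G\"ottsche-Pandharipande (\cite{GP}, section 4). Hence Theorem \ref{plane} follows.

\subsection{Parabolic ruled surfaces}
Let $X\to B$ be as in Theorem \ref{parabolic}, and normalize $L\cdot F=1$. Let $\theta$ be the class on the $\PP^1$-bundle with $\theta\cdot F=1$ and $\theta^2=0$. The condition $K\cdot L=0$ gives
\[
K=-2\theta+(2g-2)F+\sum E_i,\qquad L=\theta+\Big(g-1+\frac12\sum\alpha_i\Big)F-\sum\alpha_iE_i.
\]
The strict transform of a section $S$ is $\tilde S=\theta+\frac12S^2F-\sum_{q_i\in S}E_i$. Therefore
\begin{equation}\label{LS}
L\cdot\tilde S=g-1+\tfrac12\mu(S).
\end{equation}

\begin{prop}\label{stable}
If $(X,L)$ is parabolically stable, then $L$ contains a scalar-flat K\"ahler metric.
\end{prop}
\begin{proof}
The slopes of sections lie in finitely many cosets of $\mathbb Z$, so $\mu(S)\geq\mu_0>0$ for all $S$. We verify the assumption of Theorem \ref{paths}(1). The constants below depend only on $(X,L)$.

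Let $Z_\bullet$ be a path. The function $x(t)=Z_t\cdot F$ is convex, with values in $[0,1]$. Let $t_0$ be the first time at which $D_t\cdot F\leq1$, and put $U=\int_{t_0}^\infty\Phi(Z_t)dt$.

First we consider $t\geq t_0$. There is a section $S$ such that $\pi_*Z_t=x(t)\tilde S+V_t$, with $V_t$ supported on fibers. Every component $G$ of a fiber satisfies $-K\cdot G\geq1\geq L\cdot G$. So (\ref{flat}) gives
\begin{equation}\label{vertical}
\Phi(Z_t)\geq2L\cdot V_t-2C_0\,x\,L\cdot\tilde S,
\end{equation}
and in particular $\Phi\geq0$ when $x=0$. We also have $(K+\tilde S)\cdot G\leq0$. When $x>0$, Lemma \ref{lc} with $\Delta=\tilde S$ therefore gives
\[
\Phi(Z_t)\geq2(K+\tilde S)\cdot(L-x\tilde S-V_t)\geq2\big(L\cdot\tilde S-(2g-2)x\big).
\]
Let $h(y)=L\cdot\tilde S-(2g-2+\mu(S))y$. By (\ref{LS}), $\int_0^yh=(L\cdot\tilde S)\,y(1-y)$. Lemma \ref{convex} now shows
\[
U\geq2\mu(S)\int_{t_0}^\infty x\,dt.
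\]
Since $\mu(S)\geq\mu_0$, (\ref{LS}) bounds $L\cdot\tilde S$ by a fixed multiple of $\mu(S)$. Combining this with (\ref{vertical}), we obtain
\begin{equation}\label{tail}
\int_{t_0}^\infty(x+L\cdot Z_t)\,dt\leq C_3U.
\end{equation}

Next we consider $t<t_0$. Then $K_Y+D_t$ has nonnegative degree on the general fiber of $Y\to B$. By the weak positivity theorem for lc pairs (\cite{Cam}, Theorem 4.13, or \cite{Fuj}, Theorem 1.1), the direct image of $K_{Y/B}+D_t$ on $B$ is weakly positive. It is nonzero, so $K_{Y/B}+D_t$ is pseudoeffective. Hence
\begin{equation}\label{head}
\Phi(Z_t)\geq2(2g-2)F\cdot P_t=4(g-1)(1-x).
\end{equation}

Finally we claim that
\begin{equation}\label{time}
\frac{t_0}4\leq\int_0^{t_0}(1-x)\,dt+\int_{t_0}^\infty x\,dt.
\end{equation}
We may assume $t_0>0$. If $x(t_0)\leq\frac12$, the first integral is at least $t_0/4$ by convexity. Otherwise convexity gives $x(t_0+u)\geq\frac12-\frac u{2t_0}$, and the second integral is at least $t_0/4$.

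Since $L\cdot Z_t\leq L^2$, the inequalities (\ref{tail}), (\ref{head}) and (\ref{time}) give $\int_0^\infty L\cdot Z_t\,dt\leq C_4\cM$.
\end{proof}

For the converse we use a degeneration along a section, of the kind studied in \cite{RT} and \cite{Rol}.

\begin{lem}\label{section}
If $\mu(S)\leq0$, then there is a nonzero path with $\cM=\mu(S)$.
\end{lem}
\begin{proof}
Let $G_i$ be the component of the $i$-th singular fiber which meets $\tilde S$. For $0\leq x\leq1$, put
\[
Z(x)=x\tilde S+\sum_i(x-L\cdot G_i)_+G_i,\qquad P(x)=L-Z(x).
\]
Then $P(x)\cdot G_i=(L\cdot G_i-x)_+$. The class $P(1)$ has degree zero on all components of fibers, and $P(1)\cdot\tilde S=L\cdot\tilde S-\mu(S)>0$. So $P(1)$ is a positive multiple of $F$. The function $P(x)\cdot\tilde S$ is concave, and positive at $x=0$ and $x=1$. Since $P(x)-P(1)$ is effective and supported on $\tilde S+\sum G_i$, we conclude that $P(x)$ is nef.

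Thus $Z_t=Z((1-t)_+)$ is a path on $X$. We have $(K+\tilde S)\cdot G_i=0$, and $P(x)\cdot G_i=0$ whenever $G_i$ occurs in $Z(x)$. By (\ref{LS}),
\[
\cM=2\int_0^1\big(L\cdot\tilde S-(2g-2)x\big)dx=\mu(S).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{parabolic}]
In the stable case, existence is Proposition \ref{stable}. If there are two disjoint sections of slope zero containing all the $q_i$, existence is the theorem of LeBrun and Singer (\cite{LeB}, and \cite{LS}, section 3).

Conversely, suppose $L$ contains a scalar-flat metric. By Theorem \ref{paths}(2) and Lemma \ref{section}, all slopes are nonnegative, and they are positive if $Aut_0(X)$ is trivial. Suppose $Aut_0(X)$ is nontrivial. It acts trivially on $B$, so it is linear, and it is reductive by the Matsushima-Lichnerowicz theorem. Hence it contains a copy of $\mathbb C^*$. This action descends to the $\PP^1$-bundle, where its fixed locus consists of two disjoint sections $S_0$, $S_\infty$ which contain all the $q_i$. Then $\mu(S_0)+\mu(S_\infty)=0$, so both slopes vanish.
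\end{proof}

\section{Appendix}

Our purpose here is to prove Proposition \ref{slice}. Let $\tau$ be the coordinate on $\mathbb A^1\subset\PP^1$.

We start with a test configuration as in point (1). The class $L-L^a$ pulls back to zero on any component of $\cX_0$ which does not dominate $X$. It follows that $L^a-\cD$ is ample on every component of every fiber. Choose a rational ample class $L'$ such that $L^a-L'$ is ample and $L'-\cD$ is relatively ample. Fix $m$ sufficiently divisible.

Let $\fa_k\subset\mathcal O_X$ be the base ideal of the space of sections $u\in H^0(X,mL')$ for which $\tau^ku$ extends to a section of $m(L'-\cD)$ over $\mathbb A^1$. These ideals increase with $k$, we have $\fa_0\neq0$, and $\fa_k=\mathcal O_X$ for large $k$. The flag ideal $\fa=\sum_k\tau^k\fa_k$ satisfies $\fa\,\mathcal O_\cX=\mathcal O_\cX(-m\cD)$.

Let $(Y,\Theta)$ be a log resolution of all the $\fa_k$, and write $\fa_k\mathcal O_Y=\mathcal O_Y(-mW_k)$. Each $L'-W_k$ is nef. For $G\subset\Theta$, let $z_G$ be the largest convex function on $[0,\infty)$ such that
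\[
z_G(k/m)\leq\ord_GW_k\qquad\text{for all }k\geq0,
\]
and put $Z_t=\sum z_G(t)G$. For an irreducible curve $C\subset Y$, let $T_C$ be the first time at which the coefficient of $C$ in $Z_t$ vanishes.

We compute intersection numbers on an equivariant resolution $\mathcal Y$ which dominates both $\cX$ and $Y\times\PP^1$, and agrees with the latter away from the central fiber. The number $\Ent$ can be computed on $\mathcal Y$, since $\cL^2\cdot E=0$ for the components $E$ contracted in $\cX$.

\begin{lem}
$Z_\bullet$ is a path.
\end{lem}
\begin{proof}
Fix $t$ and an irreducible curve $C$. There is a convex combination $W$ of two of the $W_k$ such that $W\geq Z_t$, with equality along $C$. Then
\[
(L'-Z_t)\cdot C\geq(L'-W)\cdot C\geq0.
\]
So $L'-Z_t$ is nef, and $P_t$ is nonnegative on curves. The restriction of $\cL$ to the strict transform of $Y\times\{0\}$ is the pullback of $P_0$, so $P_0$ is nef. Since $P_t-P_0$ is effective, $P_t$ is nef.
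\end{proof}

\begin{lem}\label{curve}
Let $C\subset Y$ be a smooth irreducible curve, and $\bar C\subset\mathcal Y$ the strict transform of $C\times\PP^1$. Then
\begin{equation}\label{A1}
\cL^2\cdot\bar C\leq-2T_C\,L\cdot C-2\int_{T_C}^\infty Z_t\cdot C\,dt.
\end{equation}
Moreover, for every $\xi\in H^{1,1}(Y,\R)$,
\begin{equation}\label{A2}
\xi\cdot\cL^2=\xi\cdot\cD^2=-2\int_0^\infty\xi\cdot Z_t\,dt.
\end{equation}
\end{lem}
\begin{proof}
The restriction of $\fa$ to $C\times\mathbb A^1$ is $\tau^{mT_C}\mathfrak b$, where $\mathfrak b$ is cosupported at finitely many points $(p,0)$. Hence
\[
m^2\,\cL^2\cdot\bar C=-2m^2T_C\,L\cdot C-\sum_pe_p(\mathfrak b),
\]
where $e_p$ is the Samuel multiplicity. The ideal $\mathfrak b$ is monomial in $\tau$ and a local coordinate at $p$, so $e_p(\mathfrak b)$ is twice the area under its Newton polygon. For $k\geq mT_C$, the order of $\fa_k\mathcal O_C$ at $p$ is $m(W_k\cdot C)_p\geq m(Z_{k/m}\cdot C)_p$. The right hand side is convex in $k$, so the Newton polygon lies above its graph. This gives (\ref{A1}).

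Now let $C$ be a general very ample curve. Then $T_C=0$, and $\bar C$ is the full pullback of $C$. Since $C$ meets $\Theta$ transversally at smooth points, the Newton polygons are the rescaled graphs of the $z_G$, and (\ref{A1}) is an equality. By linearity, the outer terms of (\ref{A2}) agree for algebraic $\xi$. No component of $\cD$ dominates $Y$, so $\xi\cdot\cL^2=\xi\cdot\cD^2$ for all $\xi$. The last expression depends only on $\xi^a$, because $\cD^2$ is an algebraic cycle.
\end{proof}

\begin{lem}
One has
\begin{align}
J&\geq\int_0^\infty(L^2-P_t^2)\,dt,\label{A3}\\
\Ent&\geq2\sum_{G\subset\Theta}A(G)\int_0^{T_G}P_t\cdot G\,dt.\label{A4}
\end{align}
\end{lem}
\begin{proof}
Let $v(t)$ be the volume of the graded linear series consisting of those $u\in H^0(X,jL')$ for which $\tau^{\lfloor jt\rfloor}u$ extends to a section of $j(L'-\cD)$. The formula for the energy of a test configuration in terms of its Duistermaat-Heckman measure (\cite{BHJ}, sections 5 and 7) reads
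\[
\tfrac13(L'-\cD)^3=\int_0^\infty\big(v(t)-L'^2\big)dt.
\]
Suppose $\tau^ku$ extends. For $c>0$, apply the monomial valuation at the generic point of $G\times\{0\}$ with weight $1$ on $\tau$ and weight $c$ on $G$. We get
\[
k+c\,\ord_Gu\geq j\min_{t\geq0}\big(t+c\,z_G(t)\big).
\]
If $z_G(k/j)>0$, choose $c$ so that $-1/c$ is a slope of $z_G$ at $k/j$. This gives $\ord_Gu\geq jz_G(k/j)$. Consequently $v(t)\leq(L'-Z_t)^2$. Now $(L'-\cD)^3=3L'\cdot\cD^2-\cD^3$, so (\ref{A2}) yields
\[
-\cD^3\leq3\int_0^\infty Z_t^2\,dt.
\]
Expanding $\cL^3$ in the same way, we obtain (\ref{A3}).

Next, $K_Y+\Theta=K+\sum A(G)G$ and the pair $(Y,\Theta)$ is lc. So $a_E\geq\sum_GA(G)\ord_E(G)$, with equality if $\ord_E$ restricts to a monomial valuation for $\Theta$. Since $\cL^2\cdot E\geq0$, and the pullback of $G$ is $\bar G+\sum_E\ord_E(G)E$, we get
\[
\Ent\geq\sum_GA(G)\big(G\cdot\cL^2-\bar G\cdot\cL^2\big).
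\]
Now (\ref{A4}) follows from (\ref{A1}) and (\ref{A2}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{slice}]
Since $s\geq0$, we can combine (\ref{A2}), (\ref{A3}) and (\ref{A4}) to get
\[
M\geq\int_0^\infty\Big(2\sum_{G\subset D_t}A(G)P_t\cdot G-2K\cdot Z_t+s(L^2-P_t^2)\Big)dt.
\]
By Lemma \ref{lc} and the identity in (\ref{Kterm}), the integrand is $\Phi(Z_t)$. This proves (1).

For (2), let $Z_\bullet$ be a path on $(Y,\Theta)$. Choose an effective exceptional divisor $E_0$, zero if $Y=X$, such that $L-E_0$ is K\"ahler on $Y$. Choose $T>0$ with $Z_T=0$, and replace $Z_t$ by
\[
(1-\delta)Z_t+\delta(1-t/T)_+E_0.
\]
Now $P_t$ is K\"ahler for $t<T$. Write each coefficient as a positive combination of functions $(t_j-t)_+$, and perturb the positive constants and the $t_j$ to rational numbers. These two steps change $\cM$ and $\int(L^2-P_t^2)dt$ by arbitrarily small amounts. Here we use that $P_t\cdot G=0$ for an exceptional curve $G$ outside the support of $Z_t$.

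So we may assume that the path has rational data, with nodes $0=t_0<\dots<t_N$, that $Z_{t_N}=0$, and that $P_{t_j}$ is K\"ahler for $j<N$. Choose $L'$ rational and close to $L^a$, such that $L^a-L'$ is ample on $X$ and $L'-Z_{t_j}$ is ample on $Y$ for $j<N$. For $m$ sufficiently divisible, let $\mathfrak c_j\subset\mathcal O_X$ be the base ideal of $H^0(Y,m(L'-Z_{t_j}))\subset H^0(X,mL')$. Put
\[
\fa=\sum_j\tau^{mt_j}\mathfrak c_j.
\]
Let $\cX$ be an equivariant resolution of the blowup of $\fa$, and define $\cD$ by $\fa\,\mathcal O_\cX=\mathcal O_\cX(-m\cD)$. Then $L'-\cD$ is relatively semiample. The class $\cL=L-\cD$ is relatively nef: on the strict transform of $X\times\{0\}$ it is given by $P_0$, and on the other components of $\cX_0$ it agrees with $L^a-\cD$.

The computations above apply to this flag ideal, and the associated path is $Z_\bullet$. It remains to see that they are equalities.
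\begin{itemize}
\item In (\ref{A1}) for $C=G\subset\Theta$, the Newton polygon at a point of $G\cap G'$ is the rescaled graph of $z_{G'}$ on $[T_G,\infty)$, because $T_G$ is one of the $t_j$.
\item For $t\leq t_N$, the pair $(t,Z_t)$ is a convex combination of two of the $(t_i,Z_{t_i})$. So for rational $t$ and divisible $j$, the ideal $\tau^{jt}\mathcal O_Y(-jZ_t)$ lies in the integral closure of $\fa^{j/m}$ on $Y\times\mathbb A^1$. Hence $v(t)=(L'-Z_t)^2$, and (\ref{A3}) is an equality.
\item Every component $E$ with $\cL^2\cdot E>0$ appears on the normalized blowup of $Y\times\PP^1$ along $\fa$. There $\fa$ is monomial in $\tau$ and the local equations of $\Theta$, so $\ord_E$ is monomial. Hence (\ref{A4}) is an equality.
\end{itemize}
Therefore $M=\cM(Z_\bullet)$ and $J=\int_0^\infty(L^2-P_t^2)dt$, as required.
\end{proof}

\end{document}
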